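\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in,a4paper]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Laz}{\mathbb{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fa}{\mathfrak{a}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\KK}{K}
\DeclareMathOperator{\KO}{KO}
\DeclareMathOperator{\MR}{MR}
\DeclareMathOperator{\MU}{MU}
\DeclareMathOperator{\MO}{MO}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator*{\colim}{colim}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
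\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\title{Algebraic Cycles and Real Cobordism of Real Algebraic Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a smooth real algebraic variety, in the sense of Bochnak, Coste and Roy, whose real locus is compact. We prove that the algebraic cobordism ring of $X$ embeds in the Real cobordism ring of $X(\R)$. This is the analogue, for cycles of every codimension and with integral coefficients, of the fact that topologically isomorphic algebraic vector bundles over $X$ are isomorphic. It follows that the Chow ring of $X$ can be read off from the algebraic Real cobordism classes, and that the Chow groups of every smooth real algebraic variety, compact or not, are finitely generated. We also obtain a necessary and sufficient condition for a cycle on a smooth projective variety to be movable off the real locus, and we bound the kernel of the Borel--Haefliger map in the middle dimension.
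\end{abstract}

\tableofcontents

\section{Introduction}

Let $Y$ be a smooth quasi-projective scheme over $\R$. The \emph{real algebraic variety} $X$ defined by $Y$ is the limit of the Zariski neighbourhoods $U$ of $Y(\R)$ in $Y$. Its functions are the regular functions on $X(\R)=Y(\R)$ in the sense of \cite{BCR}.

\begin{defn}
The \emph{Chow ring} and the \emph{algebraic cobordism ring} of $X$ are
$$\CH^*(X)=\colim_U\CH^*(U),\qquad \Omega^*(X)=\colim_U\Omega^*(U),$$
where $\Omega^*$ is the theory of Levine and Morel \cite{LM}.
\end{defn}

Thus $\CH^*(X)$ is the quotient of $\CH^*(Y)$ by the classes of the subvarieties without real points. The Chern classes of algebraic vector bundles over $X$ lie in this ring, and answers to the algebraization problem are expressed in terms of it. For example, Wang's criterion for a topological bundle over a compact fourfold to be algebraic, and his formula for $\KK_0(X)$, both involve the group $\CH^2(X)$ \cite[Theorems 4.1.8 and 4.2.5]{Wang}. One would therefore like to know what these groups are.

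For vector bundles the corresponding question has a classical answer: if $X(\R)$ is compact, then $\KK_0(X)\to\KO^0(X(\R))$ is injective \cite[\S12.3]{BCR}. The subject of this paper is whether rational equivalence on $X$ is likewise a topological relation.

The invariant that has been studied most is the Borel--Haefliger map \cite{BH}
$$\gamma:\CH^q(X)\to\HH^q(X(\R);\Z/2).$$
Let $X(\R)$ be compact of dimension $d$. The map $\gamma$ is injective for $q=1$ by a theorem of Br\"ocker \cite{Br}, for $q=d>0$ by Colliot-Th\'el\`ene and Ischebeck \cite{CTI}, and for $(d,q)=(3,2)$ by Kucharz \cite{Ku04}. Building on work of Ischebeck and Sch\"ulting \cite{IS}, Benoist proved that it is injective whenever $d<2q$ \cite[Theorem 0.4]{Be}. For $d\geq 2q$ it is not injective in general \cite{Ku04}, \cite[Theorem 0.5]{Be}. For orientable fourfolds, Wang showed that $\CH^2(X)$ is detected by $\gamma$ together with a class in $\HH^4(X(\R);\Z)$ \cite[Proposition 4.2.4]{Wang}.

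In general, the theorem on $\KK_0$ and Riemann--Roch control $\CH^q(X)$ up to a subgroup killed by $(q-1)!$. They do not say whether this subgroup is finite, and the $2$-torsion in $\CH^3$ of a smooth projective variety can be infinite \cite{Sch}.

We show that the question has a positive answer in every codimension if cohomology is replaced by Landweber's Real cobordism. We write $\MR^q$ for this theory in degree $q\rho$, where $\rho$ is the regular representation of the group of order two, and $\Laz$ for the Lazard ring.

\begin{thm}[Theorem \ref{main}]
Let $X$ be a smooth real algebraic variety with $X(\R)$ compact. Then the cycle class map
$$\cl:\Omega^*(X)\to\MR^*(X(\R))$$
is injective.
\end{thm}

Write $\MR^*_{\mathrm{alg}}(X)$ for the image of $\cl$. The theorem has the following consequences.

\begin{thm}[Theorem \ref{chow}]
Let $X$ be a smooth real algebraic variety.
\begin{enumerate}
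\item If $X(\R)$ is compact, then $\CH^*(X)\cong\MR^*_{\mathrm{alg}}(X)\otimes_{\Laz}\Z$, and the number of generators of $\CH^q(X)$ is bounded in terms of $q$ and the homotopy type of $X(\R)$.
\item In all cases, $\CH^*(X)$ is a finitely generated abelian group.
\end{enumerate}
\end{thm}

\begin{thm}[Theorem \ref{ept}]
Let $Y$ be a smooth projective scheme over $\R$. A class in $\CH^q(Y)$ is represented by a cycle whose support has no real points if and only if it has a lift to $\Omega^q(Y)$ whose class in $\MR^q(Y(\R))$ is zero.
\end{thm}

\begin{thm}[Theorem \ref{middle}]
Let $X$ be a smooth real algebraic variety of dimension $2q>0$ with $X(\R)$ compact. The kernel of $\gamma$ on $\CH^q(X)$ is a subquotient of $\HH^{2q}(X(\R);\Z)$ if $q$ is even, and of $\HH^{2q}(X(\R);\Z/2)$ if $q$ is odd. If $q$ is even and $X(\R)$ is orientable, then the cycle class maps embed $\CH^q(X)$ in $\HH^q(X(\R);\Z/2)\oplus\HH^{2q}(X(\R);\Z)$.
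\end{thm}

\begin{remark}
These results determine the relations among algebraic cycles. They do not determine which topological classes are algebraic. As with $\KK_0(X)\subseteq\KO^0(X(\R))$, the subring $\MR^*_{\mathrm{alg}}(X)$ depends on the algebraic structure of $X$.
\end{remark}

The proof has three parts. First we show that homotopic regular maps induce the same map on algebraic cobordism. By a theorem of Koll\'ar and Voisin \cite{KV}, cobordism classes come from finite covers. These are parametrized by rational varieties, and maps to rational varieties can be deformed by the methods of Bochnak, Kucharz and Banecki \cite{BK,Ba1,Ba2,Ku24}. Next we deduce that multiplication by a Bott class is injective, which lets us replace any class by the class of a smooth subvariety of large codimension. Finally, we show that a null-homotopy of the Pontryagin--Thom map of a smooth subvariety can be followed, step by step, by algebraic cobordisms.

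Several of the ideas have precedents. The factorization of cycle class maps through cobordism is due to Totaro \cite{To}, and Benoist \cite{Be} used complex cobordism to obstruct the moving of real cycles. The relation between algebraic cobordism and finite local complete intersection covers was found in \cite{EHKSY}. Huang \cite{Hu} has extended the smoothing theorem of \cite{KV} to algebraic cobordism.

Section \ref{sec:prelim} fixes the class of compact sets that we work with and recalls the two cobordism theories. Homotopy invariance is proved in Section \ref{sec:htpy}. Section \ref{sec:main} contains the other two parts of the proof, followed by the applications.

\section{Preliminaries}\label{sec:prelim}

\subsection{Weierstrass Pairs}

Schemes are quasi-projective over $\R$ unless we say otherwise. The group $C_2$ acts on their complex points by conjugation. Subsets of complex loci are understood to be invariant, and continuous maps, homotopies and sections to be equivariant. Topological vector bundles are Real in the sense of Atiyah \cite{At66}.

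For a compact set $K\subseteq U(\CC)$, let $C(K)$ be the real Banach algebra of continuous functions $f:K\to\CC$ with $f(\bar u)=\overline{f(u)}$. A \emph{Zariski neighbourhood} of $K$ is an open subscheme of $U$ whose complex locus contains $K$. For a subscheme $Z$, we abbreviate $Z(\CC)\cap K$ to $Z\cap K$.

\begin{defn}
A \emph{Weierstrass pair} $(U,K)$ consists of an affine scheme $U$ and a compact set $K\subseteq U(\CC)$ such that $\cO(U)$ has dense image in $C(K)$. The pair is \emph{smooth} if $U$ is smooth.
\end{defn}

This property is preserved by taking products, by replacing $K$ with a closed subset, and by replacing $U$ with an affine Zariski neighbourhood of $K$. We call the last operation \emph{shrinking $U$}. An algebraic vector bundle over $U$ is a summand of a trivial one, so its algebraic sections are dense in its continuous sections over $K$.

Two examples come from the Stone--Weierstrass theorem. The first is any compact set $K\subseteq U(\R)$. For the second, put
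$$P=\PP^1\times\PP^1,\qquad J=P\setminus(\text{diagonal}),\qquad \Sigma=\{(\ell,\ell^\perp)\}\subseteq J(\CC),$$
where $\perp$ refers to the standard Hermitian form on $\CC^2$. Sending an idempotent to its image and kernel identifies $J$ with the scheme of idempotent $2\times2$ matrices of rank one, and $\Sigma$ with the set of Hermitian ones. On $\Sigma$ the conjugate of a matrix entry is again a matrix entry, so $(J,\Sigma)$ is a Weierstrass pair. The first projection is an equivariant homeomorphism $\Sigma\to\PP^1(\CC)$.

\begin{lemma}\label{weier}
Let $(U,K)$ be a Weierstrass pair.
\begin{enumerate}
\item Let $Z\subseteq U$ be a closed subscheme. Its ideal $I_Z$ is dense in the ideal of functions in $C(K)$ that vanish on $Z\cap K$. In particular, if $Z\cap K=\varnothing$, then some element of $I_Z$ has no zero on $K$.
\item Let $V\to U$ be a finite morphism and let $K'\subseteq V(\CC)$ be the preimage of $K$. Then $(V,K')$ is a Weierstrass pair.
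\end{enumerate}
\end{lemma}

\begin{proof}
The closure of $I_Z$ is an ideal of $C(K)$. If $a_1,\dots,a_k$ generate $I_Z$, this ideal contains $\lambda=\sum|a_i|^2$. A function $f$ that vanishes on $Z\cap K$ is the uniform limit of $f\lambda/(\lambda+\delta)$ as $\delta\to0$. This proves the first statement.

The closure of $\cO(V)$ in $C(K')$ is a $C(K)$-module. Given $f\in C(K')$ and $u\in K$, some element of $\cO(V)$ agrees with $f$ on the finite set lying over $\{u,\bar u\}$. By properness, it is close to $f$ over a neighbourhood of $\{u,\bar u\}$. A partition of unity on $K$ now gives the second statement.
\end{proof}

\subsection{Algebraic Cobordism}

We use the following results from \cite[\S\S1.1--1.2]{LM}. The group $\Omega_*(Z)$ is generated by the classes $[W\to Z]$ of projective morphisms with $W$ smooth. On smooth schemes, graded by codimension, it is the universal oriented cohomology theory. In particular it is $\A^1$-invariant, and projective pushforward commutes with pullback in Tor-independent cartesian squares of smooth schemes. Its value on a point is $\Laz=\Z\oplus\Laz^{<0}$, and $c_1$ of a tensor product is given by the universal formal group law. For a closed subscheme $Z\subseteq U$ there is an exact localization sequence
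$$\Omega_*(Z)\to\Omega_*(U)\to\Omega_*(U\setminus Z)\to0.$$
Finally,
\begin{equation}\label{LMchow}
\Omega^*(U)\otimes_{\Laz}\Z=\CH^*(U).
\end{equation}
Since $\Omega^q(U)=0$ for $q>\dim U$, homogeneous classes whose images generate the group $\CH^*(U)$ generate $\Omega^*(U)$ as an $\Laz$-module.

For a smooth Weierstrass pair $(U,K)$, let $\Omega^*(K)$ be the colimit of $\Omega^*(U')$ over the Zariski neighbourhoods $U'$ of $K$. The real locus of a quasi-projective scheme has an affine Zariski neighbourhood. So if $X(\R)$ is compact, the ring $\Omega^*(X)$ is of this form with $K=X(\R)$.

\begin{lemma}\label{ends}
Let $(U,K)$ be a smooth Weierstrass pair, let $\mathcal U$ be a Zariski neighbourhood of $K\times\{0,1\}$ in $U\times\A^1$, and let $w\in\Omega^*(\mathcal U)$. The restrictions of $w$ to $t=0$ and $t=1$ are equal in $\Omega^*(K)$.
\end{lemma}

\begin{proof}
By localization $w$ extends to $U\times\A^1$, and by $\A^1$-invariance the extension is pulled back from $U$.
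\end{proof}

\subsection{Real Cobordism and Cycle Class Maps}\label{sec:MR}

Conjugation acts on the Thom spaces $\MU(n)$, and these form the Real cobordism spectrum $\MU_{\R}$ \cite{La,HK}. Let $S^{N\rho}$ be the one-point compactification of $\CC^N$. For a finite $C_2$-complex $K$ we put
$$\MR^q(K)=\colim_N\,[K_+\wedge S^{N\rho},\MU(q+N)]^{C_2}.$$
Real vector bundles have Thom classes in this theory, and $U\mapsto\MR^*(U(\CC))$ is an oriented cohomology theory on smooth schemes over $\R$. In fact $\MU_\R$ is the equivariant Betti realization of the motivic cobordism spectrum; see for instance \cite[Proposition 5.8]{He}. If $(U,K)$ is a smooth Weierstrass pair and $K$ is a submanifold of $U(\CC)$, we obtain a natural ring homomorphism
$$\cl:\Omega^*(K)\to\MR^*(K).$$

We need the following description of it. Let $W\subseteq U\times\A^N$ be a smooth closed subscheme of codimension $q+N$ that is finite over $U$. Then $\cl[W\to U]$ is represented by the Pontryagin--Thom map
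$$K_+\wedge S^{N\rho}\to\MU(q+N),$$
which collapses the complement of a tubular neighbourhood of $W(\CC)$. The inclusion $\A^N\subseteq\A^{N+1}$ corresponds to the transition map of the colimit.

Put $E_q=\Sigma^{q\rho}\MU_\R$. If $C_2$ acts trivially on $M$, then $\MR^q(M)=[M_+,E_q^{C_2}]$. The underlying spectrum of $E_q$ is $\Sigma^{2q}\MU$, and its geometric fixed point spectrum is $\Sigma^q\MO$. Hence there is a cofibre sequence \cite{HK}
\begin{equation}\label{isotropy}
(E_q)_{hC_2}\to E_q^{C_2}\to\Sigma^q\MO.
\end{equation}
The outer terms have finitely generated homotopy groups, so $\MR^q(M)$ is finitely generated for every finite complex $M$.

For $M=X(\R)$, the composite $\Omega^q(X)\to\MR^q(M)\to\MO^q(M)$ sends $[W\to U]$ to $[W(\R)\to M]$ and lifts the Borel--Haefliger map $\gamma$. The composite $\Omega^q(X)\to\MR^q(M)\to\MU^{2q}(M)$ lifts the map
$$\gamma_\CC:\CH^q(X)\to\HH^{2q}(M;\Z)$$
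that restricts the class of the complexified cycle to $M$.

\section{Homotopy Invariance}\label{sec:htpy}

The aim of this section is to show that pullback to $\Omega^*(K)$ depends only on the homotopy class of a map on $K$. We first reduce to rational targets.

\subsection{Finite Covers}

Our starting point is the following theorem.

\begin{thm}[{Koll\'ar and Voisin \cite[Theorem 1.6]{KV}}]\label{KVthm}
Let $T$ be a smooth projective variety over a field of characteristic zero. The group $\CH^*(T)$ is generated by the classes $f_*(D_1\cdots D_k)$, where $f:W\to T$ is flat, $W$ is smooth and projective, and the $D_i$ are divisors on $W$.
\end{thm}

\begin{prop}\label{covers}
Let $T$ be a smooth scheme and let $q\geq0$. The group $\Omega^q(T)$ is generated by the classes
$$p_*\bigl(c_1(L_1)\cdots c_1(L_q)\bigr),$$
where $p:W\to T$ is finite and flat, $W$ is smooth, and the $L_i$ are line bundles over $W$.
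\end{prop}

\begin{proof}
By resolution of singularities and localization, we may assume that $T$ is projective and connected. Consider the classes $f_*(c_1(L_1)\cdots c_1(L_k))$ with $f:W\to T$ flat and $W$ smooth and projective. By Theorem \ref{KVthm} and \eqref{LMchow}, they generate $\Omega^*(T)$ as an $\Laz$-module. They even generate it as a group, since multiplication by $[B]\in\Laz$ replaces $W$ with $W\times B$.

Take such a class of degree $q$ with $W$ connected. Let $r$ be the relative dimension of $f$, so that $k=q+r$. If $r=0$, then $f$ is finite. Suppose that $r>0$. Choose a very ample line bundle $A$ over $W$, and for $t\in\Z$ put
$$\varphi(t)=f_*\bigl(c_1(L_1\otimes A^t)\,c_1(L_2)\cdots c_1(L_k)\bigr).$$
The class $c_1(L_1\otimes A^t)$ is a finite sum $\sum a_{ij}(t)\,c_1(L_1)^ic_1(A)^j$. Here $a_{ij}(t)\in\Laz$ is the coefficient of $u^iv^j$ in $\exp(\log u+t\log v)$, formed with the exponential and logarithm of the universal formal group law. This coefficient is a polynomial in $t$ over $\Laz\otimes\mathbb Q$, and $\Laz$ is torsion-free. Hence some iterated finite difference of $\varphi$ vanishes identically. It follows that $\varphi(0)$ is an integral combination of values $\varphi(t)$ with $t$ as large as we like.

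Fix $t_0$ such that $L_1\otimes A^{t_0}$ is globally generated. For $t>t_0$, containing a given integral subvariety of positive dimension imposes more than $t-t_0$ conditions on $|L_1\otimes A^t|$. So for large $t$, a general member $W'$ of this linear system is smooth and contains no component of any geometric fibre of $f$. Then $W'\to T$ is a morphism of smooth schemes with fibres of the expected dimension $r-1$, hence is flat. The class $\varphi(t)$ is the pushforward of $c_1(L_2)\cdots c_1(L_k)$ from $W'$, and induction on $r$ finishes the proof.
\end{proof}

Recall Jouanolou's device: every quasi-projective scheme is the base of a torsor under a vector bundle whose total space is affine. Morphisms from affine schemes lift to this torsor.

\begin{coro}\label{hilb}
Let $T$ be smooth, affine and connected. Each class in Proposition \ref{covers} is the pullback of a class in $\Omega^q(H)$ along a morphism $T\to H$, where $H$ is a smooth affine variety that is rational over $\R$.
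\end{coro}

\begin{proof}
Let $n\geq1$ be the degree of $p:W\to T$. As $W$ is affine, for large $m$ there is a closed embedding of $W$ in $B=\A^m\times(\PP^m)^q$ under which $L_i$ is the pullback of $\cO(1)$ from the $i$-th projective factor. The fibres of $p$ are local complete intersections, because $p$ is a flat morphism between smooth schemes. So $p$ is classified by a morphism to the open subscheme $\mathcal H$ of the Hilbert scheme of $B$ that parametrizes finite local complete intersections of length $n$.

Such a subscheme is cut out near each of its points by $\dim B$ equations, and any perturbation of these equations is a flat deformation. Its deformations are therefore unobstructed, with or without a marked point, and a general deformation is reduced. Hence $\mathcal H$ and the total space $\mathcal W$ of the universal family are smooth, and $\mathcal H$ is birational to the $n$-th symmetric power of an affine space. This symmetric power is rational: a general set of $n$ points is determined by the monic polynomial whose roots are their first coordinates, together with the polynomials of degree less than $n$ that interpolate their other coordinates.

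Since $\mathcal W\to\mathcal H$ is flat and $W=T\times_{\mathcal H}\mathcal W$ is smooth, our class is the pullback of the class defined by the same formula on $\mathcal H$. We take for $H$ a Jouanolou device over $\mathcal H$.
\end{proof}

\subsection{Maps to Rational Varieties}

Let $H\subseteq\A^n$ be a smooth closed integral subscheme that is rational over $\R$. The next lemma is Banecki's theorem \cite{Ba2}, and we follow his argument. We include the proof because we need the statement at non-real points as well.

\begin{lemma}\label{retract}
Let $y$ be a closed point of $H$. There are a polynomial $Q$ on $\A^n$ with $Q(y)\neq0$ and a vector $R$ with entries in $I_H$ such that $x\mapsto x+R(x)/Q(x)$ maps $\{Q\neq0\}$ into $H$.
\end{lemma}

\begin{proof}
Let $d=\dim H$. Extend a birational map $H\dashrightarrow\A^d$ to a rational map on $\A^n$ and compose it with its inverse. This gives a rational retraction $r(x)=x+R_0(x)/Q_0(x)$ onto $H$, where $Q_0\notin I_H$ and $R_0$ has entries in $I_H$. We may assume that $Q_0(y)=0$. Let $Z$ be the Cartier divisor of $H$ defined by $Q_0$.

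Let $\pi:\A^n\to\A^d$ be a general real linear map. Then $\pi|_H$ is \'etale at $y$ and $\pi|_Z$ is finite. As $\dim Z<d$, the fibre of $\pi$ through a complex point over $y$ contains no other point of $Z(\CC)$. So $\pi|_Z$ is a closed immersion over a neighbourhood of $\pi(y)$. Over this neighbourhood put $S=\pi^{-1}(\pi(Z))$, and let $\psi:S\to Z$ be the retraction induced by $\pi$. Near $y$, the scheme $S\cap H$ is \'etale over $\pi(Z)$ and has $Z$ as a section. Thus $S\cap H=Z$ near $y$. By flat descent $\pi(Z)$ is a Cartier divisor at $\pi(y)$, so $S$ is defined by a single element $F$ of the local ring $\cO=\cO_{\A^n,y}$.

The map $\psi$ on $S$ and the identity of $H$ agree on $S\cap H$. So there is $\phi\in\cO^n$ with $\phi\equiv x\pmod{I_H}$ and $\phi\equiv\psi\pmod F$. Then $Q_0\circ\phi=uF$ for some $u\in\cO$. This element is a unit, because $Q_0$ and $F$ generate the same nonzero ideal of $\cO_{H,y}$. The entries of $R_0\circ\phi$ lie in $(F)\cap I_H\cO=FI_H\cO$. Consequently
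$$r\circ\phi=\phi+\frac{R_0\circ\phi}{Q_0\circ\phi}$$
is regular at $y$, is congruent to $x$ modulo $I_H$, and takes values in $H$. It remains to clear denominators.
\end{proof}

Local retractions can be assembled into a spray. For real points this is due to Banecki \cite{Ba1} and Kucharz \cite{Ku24}, following \cite{BK}.

\begin{prop}\label{spray}
There are an integer $N$, an open subscheme $\mathcal S\subseteq H\times\A^N$ containing $H\times0$, an open subscheme $\mathcal T\subseteq H\times H$ containing the diagonal, and morphisms $\sigma:\mathcal S\to H$ and $\tau:\mathcal T\to\A^N$ with the following properties. We have $\sigma(y,0)=y$, and for $(y,z)\in\mathcal T$ we have $(y,\tau(y,z))\in\mathcal S$ and
$$\sigma(y,\tau(y,z))=z.$$
\end{prop}

\begin{proof}
Choose pairs $(Q_1,R_1),\dots,(Q_k,R_k)$ as in Lemma \ref{retract} such that the $Q_i$ have no common zero on $H$. On $H\times\A^n$ we can write
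$$Q_i(y+Q_i(y)^2v)=Q_i(y)\bigl(1+P_i(y,v)\bigr),\qquad R_i(y+Q_i(y)^2v)=Q_i(y)^2G_i(y,v),$$
where $P_i$ and the entries of $G_i$ lie in the ideal generated by the entries of $v$. Put
$$\sigma_i(y,v)=y+Q_i(y)^2v+\frac{Q_i(y)\,G_i(y,v)}{1+P_i(y,v)}.$$
This morphism is defined near $H\times0$ and satisfies $\sigma_i(y,0)=y$. Where $Q_i(y)\neq0$, it is the $i$-th retraction applied to $y+Q_i(y)^2v$. By density it takes values in $H$. Define
$$\sigma(y,v_1,\dots,v_k)=\sigma_k(\cdots\sigma_2(\sigma_1(y,v_1),v_2)\cdots,v_k).$$

Let $\fj$ be the ideal of the diagonal of $H\times H$, let $A=(1+\fj)^{-1}\cO(H\times H)$, and let $y,z\in H(A)$ be the two projections. We choose integers $e_k,\dots,e_1\geq2$ in this order. Once $e_{i+1},\dots,e_k$ are chosen, put
$$\fa_i=\bigl(Q_{i+1}(z)^{e_{i+1}},\dots,Q_k(z)^{e_k}\bigr)\subseteq A,\qquad B_i=A/\fa_i\fj.$$
As $B_i$ is Noetherian, we can take $e_i$ so large that $Q_i(z)^{e_i-2}B_i$ has no $Q_i(z)$-torsion. Note that $\fa_k=0$ and $\fa_0=A$.

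Starting from $y_0=y$, we construct vectors $v_i\in\fj A^n$ such that the points $y_i=\sigma_i(y_{i-1},v_i)\in H(A)$ satisfy $y_i\equiv z\pmod{\fa_i\fj}$. Suppose that $y_{i-1}$ is given. In $B_i$, the entries of $z-y_{i-1}$ lie in $Q_i(z)^{e_i}\fj B_i$. In particular $Q_i(y_{i-1})$ is a unit multiple of $Q_i(z)$ in $B_i$. So there is $v_i\in Q_i(z)^{e_i-2}\fj A^n$ such that
$$z=y_{i-1}+Q_i(y_{i-1})^2v_i\quad\text{in }B_i^n.$$
The equation $R_i(z)=0$ gives $Q_i(z)^2G_i(y_{i-1},v_i)=0$ in $B_i^n$. The entries of $G_i(y_{i-1},v_i)$ lie in $Q_i(z)^{e_i-2}B_i$, so they vanish by the choice of $e_i$. Hence $\sigma_i(y_{i-1},v_i)=z$ in $B_i^n$, as required.

In the end $y_k=z$. The vector $\tau=(v_1,\dots,v_k)$ is defined on a neighbourhood of the diagonal, and has the stated properties on a smaller one.
\end{proof}

\begin{thm}\label{htpy}
Let $(U,K)$ be a smooth Weierstrass pair and let $T$ be any smooth scheme. Let $f_0,f_1:U\to T$ be morphisms whose restrictions $K\to T(\CC)$ are equivariantly homotopic. Then
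$$f_0^*=f_1^*:\Omega^*(T)\to\Omega^*(K).$$
\end{thm}

\begin{proof}
We may assume that $U$ and $T$ are connected. The maps $f_0$ and $f_1$ lift to a Jouanolou device over $T$. The homotopy lifts to a homotopy between the lifts, because sections of a bundle of affine spaces can be patched by a partition of unity. So we may assume that $T$ is affine. The $\Laz$-module $\Omega^*(T)$ is generated in degrees $q\geq0$. By Proposition \ref{covers} and Corollary \ref{hilb}, we may therefore assume that $T=H$ is rational.

Use the notation of Proposition \ref{spray}. Subdividing the homotopy gives continuous maps $h_0,\dots,h_m:K\to H(\CC)$ with $h_0=f_0|_K$ and $h_m=f_1|_K$, such that each $(h_i,h_{i+1})$ maps $K$ into $\mathcal T(\CC)$. Each $h_i$ is a uniform limit of morphisms defined on Zariski neighbourhoods of $K$. Indeed, let $g$ be such a morphism close to $h_i$, and approximate the continuous map $\tau(g,h_{i+1})$ by some $v\in\cO(U)^N$. Then $\sigma(g,v)$ is defined near $K$ and approximates $h_{i+1}$.

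After shrinking $U$, we thus have morphisms $f_0=g_0,g_1,\dots,g_m=f_1$ such that each $(g_i,g_{i+1})$ maps $U$ into $\mathcal T$. The morphism $\sigma(g_i,t\,\tau(g_i,g_{i+1}))$ is defined near $K\times\{0,1\}$ in $U\times\A^1$. It equals $g_i$ for $t=0$ and $g_{i+1}$ for $t=1$. Lemma \ref{ends} gives $g_i^*=g_{i+1}^*$.
\end{proof}

\section{Cycles over Compact Varieties}\label{sec:main}

Until Section \ref{sec:appl}, $(U,K)$ denotes a smooth Weierstrass pair.

\subsection{The Bott Class}

Let $h_1,h_2\in\Omega^1(P)$ be the first Chern classes of $\cO(1,0)$ and $\cO(0,1)$, and let $\beta\in\Omega^1(J)$ be the restriction of $h_1$. We have $h_1^2=h_2^2=0$, and $\cO(1,1)$ is trivial over $J$. The formal group law therefore gives
\begin{equation}\label{rulings}
h_2|_J=-\beta,\qquad c_1(\cO(1,-1))\,h_1=-h_1h_2.
\end{equation}

\begin{prop}\label{bott}
Multiplication by $\beta$ is an injective map $\Omega^q(K)\to\Omega^{q+1}(K\times\Sigma)$.
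\end{prop}

The reason is that $L=\cO(1,-1)$ can be deformed holomorphically to the trivial bundle on the complement of $\Sigma$. This family of line bundles is familiar from the theory of hyperbolic monopoles \cite{At87}. The deformation is not algebraic, but Theorem \ref{htpy} allows us to use it.

\begin{proof}
We may assume that $U$ is connected and $K$ is nonempty. Let $x\in\Omega^q(U)$ be a class such that $x\beta=0$ in $\Omega^*(K\times\Sigma)$.

\emph{Step 1. A family of curves.}
By Lemma \ref{weier}, $x\beta$ vanishes on a principal open subscheme of $U\times J$ that contains $K\times\Sigma$. Its complement in $U\times P$ is a reduced Cartier divisor $D$. By localization,
$$xh_1=\sum_in_i\,[W_i\to U\times P],$$
where each $W_i$ is smooth and maps projectively to $D$. The set of $u\in U$ such that $D$ contains $u\times P$ is closed and does not meet $K$. After shrinking $U$ we may assume that it is empty. Then $D\to U$ is a flat projective family of curves.

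\emph{Step 2. A parameter space.}
Let $k$ and $N$ be positive integers, to be chosen in Step 3. Let $T\to U$ be the scheme of morphisms $\phi:D_u\to\PP^{N-1}$ such that $\HH^1(D_u,\phi^*\cO(1))=0$. Through graphs, it is an open subscheme of a relative Hilbert scheme, so it is a disjoint union of quasi-projective schemes. Only finitely many of these will be used. Since $D_u$ is a curve, the Euler sequence gives $\HH^1(D_u,\phi^*T_{\PP^{N-1}})=0$. Hence $T$ is smooth over $U$.

Let $\mathcal L$ be the line bundle $\phi^*\cO(1)\otimes\cO(-k,-k)$ over $D\times_UT$, where $\phi$ is now the universal morphism. The schemes $W_i\times_UT$ are smooth, and their projections $\pi_i$ to $T$ are projective. Put
$$y=\sum_in_i\,\pi_{i*}c_1(\mathcal L|_{W_i\times_UT})\in\Omega^q(T).$$
Suppose that $f_0,f_1:U\to T$ are sections along which $\mathcal L$ pulls back to $\cO_D$ and to $L|_D$ respectively. A section of the smooth morphism $T\to U$ is Tor-independent of each $\pi_i$. By base change, the projection formula and \eqref{rulings}, we get
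$$f_0^*y=0,\qquad f_1^*y=\pr_{U*}\bigl(c_1(L)\,xh_1\bigr)=-x.$$
By Theorem \ref{htpy}, it is enough to find such sections, after shrinking $U$, that are homotopic on $K$.

\emph{Step 3. The homotopy.}
The fibre of $L$ at $p=(\ell_1,\ell_2)$ is $\mathrm{Hom}(\ell_1,\ell_2)$. Orthogonal projection defines a continuous section $\theta$ of $L$ without zeros on $P'=P(\CC)\setminus\Sigma$. Give $P'\times\CC$ the complex structure for which the covering map
$$P'\times\CC\to L^\times|_{P'},\qquad(p,\zeta)\mapsto e^\zeta\theta(p),$$
is holomorphic. This is a holomorphic principal $\CC$-bundle over $P'$, and $(p,\zeta)\mapsto(\bar p,\bar\zeta)$ is an antiholomorphic involution of it. The characters $\zeta\mapsto e^{s\zeta}$ give a holomorphic family of line bundles $L^s$ over $P'$, with $s\in\CC$, which is compatible with conjugation. We have $L^0=\cO$ and $L^1=L$.

For $u$ in a Euclidean neighbourhood of $K$, the curve $D_u$ lies in $P'$. We apply Serre vanishing and base change for projective morphisms of complex spaces \cite[Chapters III and IV]{BS}. Since $K\times[0,1]$ is compact, we can choose $k$ such that, for all $(u,s)$ near $K\times[0,1]$, the bundle $L^s(k,k)|_{D_u}$ is globally generated and has no $\HH^1$. Its spaces of sections then form a holomorphic vector bundle $\mathcal V$ near $K\times[0,1]$. Taking $k$ large enough, we also ensure that the algebraic direct images $\mathcal V_0$ and $\mathcal V_1$ of $\cO_D(k,k)$ and $L(k,k)|_D$ are vector bundles over $U$. By GAGA they agree with $\mathcal V$ for $s=0$ and $s=1$.

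Choose a surjection $\cO_U^N\to\mathcal V_0$. It defines a section $f_0$ as in Step 2. By the homotopy invariance of Real vector bundles, it extends to a continuous surjection $\CC^N\to\mathcal V$ over $K\times[0,1]$. Approximate its restriction to $s=1$ by an algebraic map $\cO_U^N\to\mathcal V_1$. Joining the two by a linear homotopy, we may assume that this restriction is algebraic. After shrinking $U$, it defines a section $f_1$ as in Step 2.

The surjections from $\CC^N$ onto the fibres of $\mathcal V$ form a complex manifold. It carries a holomorphic family of morphisms $D_u\to\PP^{N-1}$ whose graphs form a flat family, so it maps holomorphically and equivariantly to $T(\CC)$. Our continuous family of surjections therefore gives a homotopy $K\times[0,1]\to T(\CC)$ from $f_0$ to $f_1$.
\end{proof}

\subsection{Null-Cobordant Subvarieties}

Fix $c\geq1$. Transversality is not available for equivariant maps $K\to\MU(c)$. We will therefore keep track of the equations of zero sets, and not only of the sets themselves.

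\begin{defn}
An \emph{equation} on $K$ is a triple $(O,E,s)$, where $O\subseteq K$ is open, $E$ is a Real vector bundle of rank $c$ over $O$, and $s$ is a continuous section of $E$ with compact zero set. Two equations are \emph{equivalent} if they have the same zero set and are isomorphic on a neighbourhood of it. A \emph{move} replaces $s$ with a section $s'$ that agrees with $s$ outside a compact subset of $O$.
\end{defn}

A map $h:K\to\MU(c)$ gives an equation: $O$ is the set where $h$ avoids the base point, and $E$ and $s$ are the pullbacks of the universal bundle and its tautological section.

Let $Z\subseteq U$ be a smooth closed subscheme of codimension $c$, with normal bundle $N_Z$. Let $a=(a_1,\dots,a_k)$ be a column of generators of $I_Z$. Its derivative is an injective bundle map $da:N_Z\to\cO_Z^k$.

\begin{defn}
An equation $(O,E,s)$ \emph{defines} $Z$ if its zero set is $Z\cap K$ and, for some choice of $a$, there is a continuous bundle map $w:\CC^k\to E$ over $O$ such that $s=wa$ and $w\circ da:N_Z\to E$ is an isomorphism over $Z\cap K$.
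\end{defn}

\begin{lemma}\label{defines}
\begin{enumerate}
\item The property of defining $Z$ is invariant under equivalence.
\item Let $(O,E,s)$ have zero set $Z\cap K$. Suppose that near this set $(E,s)$ extends to a $C^\infty$ bundle and section on an open subset of $U(\CC)$. If the extended section vanishes along $Z(\CC)$ and its normal derivative is a $\CC$-linear isomorphism, then the equation defines $Z$.
\item If $(O,E,s)$ defines $Z$ and $C\subseteq O$ is compact, then $|s|\geq\kappa|a|$ on $C$ for some $\kappa>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $a^*$ be the conjugate transpose of $a$. Away from the zero set, $w=sa^*/|a|^2$ solves $s=wa$, and solutions can be patched by a partition of unity. This proves (1).

For (2), choose a $C^\infty$ map $w_0$ such that $w_0\circ da$ is the normal derivative of $s$ along $Z(\CC)$. Then $s-w_0a=O(|a|^2)$. So $w=w_0+(s-w_0a)a^*/|a|^2$ extends continuously by $w_0$ over $Z\cap K$, and $s=wa$.

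Statement (3) is local and is clear away from $Z\cap K$. Near a point of $Z\cap K$, write $a=Bb$, where $b$ is a column of $c$ local equations of $Z(\CC)$ and $B$ is a holomorphic matrix. Then $wB$ is invertible near this point, so $|s|$, $|b|$ and $|a|$ are comparable there.
\end{proof}

The next lemma says that, up to a small error, every move is realized by an algebraic cobordism. The bundle $E$ need not be algebraizable, so the deformation has to be made on an \'etale cover. We complete this cover to a finite one and prevent zeros from appearing on the other sheets over $K$.

\begin{lemma}\label{move}
Suppose that $(O,E,s)$ defines $Z$ and that $s'$ is obtained from $s$ by a move. There is a compact set $C\subseteq O$ with the following property. There are sections $s''$, equal to $s'$ outside $C$ and arbitrarily close to $s'$ on $C$, such that $(O,E,s'')$ defines a smooth closed subscheme $Z''$ of an affine Zariski neighbourhood of $K$, and $[Z'']=[Z]$ in $\Omega^c(K)$.
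\end{lemma}

\begin{proof}
Choose $C$ so that its interior $C^\circ$ in $K$ contains $Z\cap K$ and the support of $s'-s$. Then $C^\circ$ contains the zeros of $s'$. Over $C$, realize $E$ as the image of a continuous idempotent $m\times m$ matrix $e$. Write $s=wa$ as in the definition. The approximations below can be made as good as we like, in the order in which they occur.

\emph{Step 1. A matrix that is idempotent along $Z$.}
Approximate $w$ on $C$ by an $m\times k$ matrix $\tilde w$ over $\cO(U)$, and put $j=\tilde w\circ da:N_Z\to\cO_Z^m$. Approximate $(w\circ da)^{-1}e$ on $Z\cap K$ by an algebraic map $l:\cO_Z^m\to N_Z$. Then $lj$ is close to the identity on $Z\cap K$, and after shrinking $U$ it is invertible. The matrix $\epsilon=j(lj)^{-1}l$ over $\cO(Z)$ is an idempotent with image $j(N_Z)$, and it is close to $e$ on $Z\cap K$. By Lemma \ref{weier}(1), it lifts to a matrix $A$ over $\cO(U)$ that is close to $e$ on $C$.

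\emph{Step 2. A finite cover.}
Let $\overline V\to U$ be the scheme of factorizations
$$\det(\xi-A)=F(\xi)\,G(\xi)$$
into monic polynomials of degrees $c$ and $m-c$. It is finite over $U$. The open subscheme $V$ where $F$ and $G$ are coprime is \'etale over $U$. Over $V$ we have $\cO^m=\ker F(A)\oplus\ker G(A)$. Let $\fe$ be the projection onto the rank $c$ bundle $\mathcal E=\ker F(A)$.

Over $Z$, the choice $F=(\xi-1)^c$ gives a section of $V\to U$. Its image $\widetilde Z$ is closed in $\overline V$. Over $C$, collecting the eigenvalues of $A$ near $1$ gives a continuous section, which agrees with the previous one over $Z\cap K$. We identify $C$ with its image under this section. Then $\fe$ is close to $e$ on $C$.

Let $K'$ be the preimage of $K$ in $\overline V(\CC)$. By Lemma \ref{weier}(2), $(\overline V,K')$ is a Weierstrass pair. Since $V\to U$ is \'etale, $C^\circ$ is open in $K'$. The compact set $K'\setminus C^\circ$ does not meet $\widetilde Z$.

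\emph{Step 3. An algebraic equation.}
Consider the section $\fs=\fe\tilde wa$ of $\mathcal E$. It vanishes on $\widetilde Z$, and its normal derivative there is the isomorphism $j:N_Z\to\mathcal E$. So its zero scheme is a disjoint union $\widetilde Z\sqcup Z^\dagger$. On $C$ we have $|\fs-s|\leq\|\fe\tilde w-w\|\,|a|$. By Lemma \ref{defines}(3), the only zeros of $\fs$ on $C$ are the points of $Z\cap K$. Hence the closed subset $(\overline V\setminus V)\cup Z^\dagger$ of $\overline V$ does not meet $C$.

By Lemma \ref{weier}(1), there is $g\in\cO(\overline V)$ that vanishes on this closed subset and has no zero on $C$. On $V_g=\{g\neq0\}\subseteq V$, the entries of $\fs$ generate the ideal of $\widetilde Z$. By the same lemma, there is $b\in\cO(\overline V)$ in the ideal of $\widetilde Z$ that has no zero on $K'\setminus C^\circ$. Write $b=\lambda\fs$ with $\lambda$ a row vector over $\cO(V_g)$. Choose $n$ such that $g^n\lambda\fe$ is the restriction of a row vector $\mu$ over $\cO(\overline V)$.

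\emph{Step 4. The deformation.}
The function that equals $g^{-n}(s'-s)$ on $C$ and $0$ on $K'\setminus C^\circ$ is continuous on $K'$. Approximate it by $v\in\cO(\overline V)^m$, and consider the section
$$\fs_t=\fs+t\,g^n\fe v$$
of $\mathcal E$ over $V_g\times\A^1$. Then $\fs_1$ is close to $s'$ on $C$. Let $W$ be the zero scheme of $\fs_t$. The section $\fs_0$ is transverse to zero, and the columns of $g^n\fe$ generate $\mathcal E$. By Bertini's theorem, after adding a small general real constant vector to $v$, the scheme $W$ is smooth of codimension $c$ and transverse to $t=0$ and $t=1$.

We have $\lambda\fs_t=b+t\mu v$. The right side is a function on $\overline V\times\A^1$, so it vanishes on the closure $\overline W$ of $W$. Since $v$ is small on $K'\setminus C^\circ$, this function has no zero on $(K'\setminus C^\circ)\times\{0,1\}$. Hence every point of $\overline W$ over $K\times\{0,1\}$ lies in $C^\circ\times\{0,1\}$, and in particular in $W$.

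It follows that the fibre of the finite morphism $\overline W\to U\times\A^1$ over a point of $K\times\{0,1\}$ is empty or a single reduced point. By Nakayama's lemma, there is a Zariski neighbourhood of $K\times\{0,1\}$ over which this morphism is a closed immersion and $\overline W=W$. We regard $W$ as a smooth closed subscheme of this neighbourhood. Its fibre at $t=0$ agrees with $Z$ on a Zariski neighbourhood of $K$. Let $Z''$ be its fibre at $t=1$. Lemma \ref{ends} gives $[Z'']=[Z]$ in $\Omega^c(K)$.

By Lemma \ref{defines}(2), the equation $(C^\circ,\mathcal E,\fs_1)$ defines $Z''$, and $e:\mathcal E\to E$ is an isomorphism over $C$. Let $\chi$ be a cutoff function, fixed at the start, that is supported in $C^\circ$ and equals $1$ near the zeros of $s'$. Put $s''=s'+\chi\cdot(e\fs_1-s')$. If the approximations are good enough, the zeros of $s''$ and of $\fs_1|_C$ lie in the interior of $\{\chi=1\}$. Then $(O,E,s'')$ is equivalent to $(C^\circ,\mathcal E,\fs_1)$, so it defines $Z''$.
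\end{proof}

\begin{prop}\label{null}
Let $Z\subseteq U$ be a smooth closed subscheme of codimension $c$, and let $h:K\to\MU(c)$ be a map whose equation defines $Z$. If $h$ is equivariantly homotopic to the constant map at the base point, then $[Z]=0$ in $\Omega^c(K)$.
\end{prop}

\begin{proof}
The homotopy $h_t$ takes values in the Thom space over a finite Grassmannian. Away from the base point, write $h_t=(E_t,s_t)$ with $s_t\in E_t\subseteq\CC^m$. At the base point put $|s_t|=\infty$. Let $e_t$ be the orthogonal projection onto $E_t$.

By uniform continuity, the following holds whenever $|t'-t|$ is small enough. On $O=\{|s_t|<3\}$, the map $h_{t'}$ avoids the base point, $|s_{t'}-s_t|<1$, and $e_t:E_{t'}\to E_t$ is an isomorphism. Moreover, all zeros of $s_{t'}$ lie in $\{|s_t|<1\}$. Let $\chi:O\to[0,1]$ equal $1$ where $|s_t|\leq1$ and $0$ where $|s_t|\geq2$. Replacing $s_t$ with $s_t+\chi\cdot(e_ts_{t'}-s_t)$ is a move on $O$, and the result is equivalent to the equation of $h_{t'}$. Hence finitely many moves and equivalences lead from the equation of $h$ to an equation without zeros.

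We show that $[Z]=0$ whenever $Z$ is defined by an equation that admits such a chain, by induction on the number $r$ of moves. If $r=0$, then $Z\cap K=\varnothing$ and there is nothing to prove. Otherwise let the first move replace $s_1$ with $s_1'$. Lemma \ref{move} gives $s_1''$ close to $s_1'$ that defines some $Z''$ with $[Z'']=[Z]$. It suffices to find a chain with $r-1$ moves that starts from $s_1''$.

If $r=1$, then $s_1'$ has no zeros, and so neither has $s_1''$. If $r>1$, let the second move replace $s_2$ with $s_2'$. Identify $s_1'$ with $s_2$ on a neighbourhood of their common zero set. Choose a cutoff function $\chi$ that has compact support in this neighbourhood and equals $1$ near the zero set. When $s_1''$ is close enough to $s_1'$, its equation is equivalent to that of $s_2+\chi\cdot(s_1''-s_1')$. A single move takes the latter section to $s_2'$, and the rest of the chain is unchanged.
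\end{proof}

\subsection{The Injectivity Theorem}

We now combine Propositions \ref{covers}, \ref{bott} and \ref{null}.

\begin{thm}\label{main}
Let $(U,K)$ be a smooth Weierstrass pair such that $K$ is a submanifold of $U(\CC)$. Then $\cl:\Omega^*(K)\to\MR^*(K)$ is injective. In particular, if $X$ is a smooth real algebraic variety and $X(\R)$ is compact, then $\cl:\Omega^*(X)\to\MR^*(X(\R))$ is injective.
\end{thm}

\begin{proof}
Let $x\in\Omega^q(K)$ satisfy $\cl(x)=0$. After shrinking $U$, we may assume that $x$ comes from $\Omega^q(U)$. By Proposition \ref{bott} and the multiplicativity of $\cl$, we are free to replace $(U,K,x)$ with $(U\times J,K\times\Sigma,x\beta)$.

Doing so repeatedly, we arrange that $q\geq0$. Line bundles over affine schemes are globally generated. So by Proposition \ref{covers} and Bertini's theorem,
$$x=[W_1\to U]-[W_2\to U],$$
where $W_1$ and $W_2$ are smooth and finite over $U$. Let $F_1,F_2\subseteq J$ be fibres of the two projections over real points. By \eqref{rulings}, their classes are $\beta$ and $-\beta$. Hence $x\beta$ is the class of the finite morphism
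$$(W_1\times F_1)\sqcup(W_2\times F_2)\to U\times J.$$
After one more replacement, we may therefore assume that $q\geq1$ and $x=[p:W\to U]$, with $W$ smooth and $p$ finite.

Choose a closed embedding $(p,\iota):W\to U\times\A^N$. Since $\cl(x)=0$, we can increase $N$ so that the Pontryagin--Thom map $K_+\wedge S^{N\rho}\to\MU(q+N)$ is equivariantly null-homotopic.

As $p$ is finite, $W$ is closed in $U\times(\PP^1)^N$. The finite morphism
$$W\times\A^1\to U\times(\PP^1)^N\times\A^1,\qquad(z,t)\mapsto(p(z),t\,\iota(z),t),$$
shows that its class there is $x$ times the class of a real point of $(\PP^1)^N$. Let $Z\subseteq U\times J^N$ be the preimage of $W$ under the smooth morphism induced by the first projection $J\to\PP^1$. Then $Z$ is smooth of codimension $q+N$, and $[Z]=x\beta^N$.

The composite
$$K\times\Sigma^N\cong K\times\PP^1(\CC)^N\to K_+\wedge S^{N\rho}\to\MU(q+N)$$
is null-homotopic, and by Lemma \ref{defines}(2) its equation defines $Z$. Proposition \ref{null} gives $x\beta^N=0$ in $\Omega^*(K\times\Sigma^N)$. Applying Proposition \ref{bott} $N$ times, we get $x=0$ in $\Omega^*(K)$.
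\end{proof}

\begin{remark}
The theorem also applies to $U\otimes_\R\CC$, viewed as a scheme over $\R$, and to the preimage of $X(\R)$ in it. In this case it says that $\Omega^*(X\otimes_\R\CC)\to\MU^{2*}(X(\R))$ is injective.
\end{remark}

\subsection{Some Applications}\label{sec:appl}

\subsubsection{Chow Rings}

\begin{thm}\label{chow}
Let $X$ be a smooth real algebraic variety.
\begin{enumerate}
\item If $X(\R)$ is compact, there is a ring isomorphism
$$\CH^*(X)\cong\MR^*_{\mathrm{alg}}(X)\otimes_{\Laz}\Z.$$
The group $\CH^q(X)$ needs no more generators than $\MR^q(X(\R))$ does.
\item In all cases, $\CH^*(X)$ is a finitely generated abelian group.
\end{enumerate}
\end{thm}

\begin{proof}
The isomorphism follows from Theorem \ref{main} and \eqref{LMchow}, since tensor products commute with colimits. It exhibits $\CH^q(X)$ as a subquotient of $\MR^q(X(\R))$, which is finitely generated by Section \ref{sec:MR}.

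In general, let $X$ be defined by $Y$, and let $X'$ be the real algebraic variety defined by a smooth projective compactification of $Y$. Then $X'(\R)$ is compact and $\CH^*(X')\to\CH^*(X)$ is surjective.
\end{proof}

Let $\gr^q\KK_0(X)$ denote the graded pieces of the filtration by codimension of support.

\begin{coro}
Let $X$ be a smooth real algebraic variety. The kernel of the surjection $\CH^q(X)\to\gr^q\KK_0(X)$ is finite. The Chern classes of algebraic vector bundles generate a subring of finite index in $\CH^*(X)$.
\end{coro}

\begin{proof}
For $q\geq1$, the kernel in the first statement and the quotient in degree $q$ in the second are killed by $(q-1)!$ \cite[\S15.3]{Fu}. Both are finitely generated by Theorem \ref{chow}.
\end{proof}

\begin{remark}
Smoothness cannot be dropped. Let $Y\subseteq\A^3$ be the cone over the plane curve $C$ with equation $x^4+y^4+z^4=0$. Its only real point is the vertex, so $X$ is the spectrum of the local ring there. The divisor class group of $X$ is $\mathrm{Pic}(C)/\Z\cdot\cO(1)$, which is uncountable.
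\end{remark}

\subsubsection{Cycles without Real Points}

\begin{thm}\label{ept}
Let $Y$ be a smooth projective scheme of pure dimension $d$ over $\R$. The sequence
$$\bigoplus_Z\Omega_{d-q}(Z)\to\Omega^q(Y)\to\MR^q(Y(\R))$$
is exact, where $Z$ runs through the closed subschemes of $Y$ without real points. A class $z\in\CH^q(Y)$ is represented by a cycle whose support has no real points if and only if it has a lift to $\Omega^q(Y)$ that vanishes in $\MR^q(Y(\R))$.
\end{thm}

\begin{proof}
By Theorem \ref{main}, a class in $\Omega^q(Y)$ vanishes in $\MR^q(Y(\R))$ if and only if it vanishes on some Zariski neighbourhood of $Y(\R)$. Exactness follows by localization. The second statement follows from the first, because $\Omega_*(Z)\to\CH_*(Z)$ is surjective by resolution of singularities.
\end{proof}

\begin{remark}
Cobordism cannot be replaced here by the two cohomology classes $\gamma$ and $\gamma_\CC$, as an example of Totaro \cite{To} shows. Let $G\subseteq\mathrm{SO}(4)$ be his extraspecial group of order $32$. Let $A$ be the standard representation of $\mathrm{SO}(4)$, let $B=\Lambda^2_+A$, and let $L$ be the sign representation of $\Z/2$. Totaro proved that the class $(c_2(A)-c_2(B))\,c_1(L)$ of the complexified representations is zero in integral cohomology, but nonzero in $\MU^*\otimes_{\Laz}\Z$ of a large finite skeleton of $\mathrm B(G\times\Z/2)$.

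Choose a closed manifold that retracts onto this skeleton. By \cite{BT}, it is the real locus of a smooth real algebraic variety $X$ over which the three real bundles are algebraic. The same formula then defines a nonzero class in $\CH^3(X)$ that is killed by $\gamma_\CC$. It is also killed by $\gamma$, since $w_2(A)=w_2(B)$.
\end{remark}

\subsubsection{The Borel--Haefliger Map in the Middle Dimension}

Let $X$ be a smooth real algebraic variety of dimension $d$ such that $M=X(\R)$ is compact. The following lemma is a form of the description of algebraic bordism classes by Ischebeck and Sch\"ulting \cite{IS}.

\begin{lemma}\label{lift}
Every class $z\in\CH^q(X)$ with $\gamma(z)=0$ has a lift to $\Omega^q(X)$ that vanishes in $\MO^q(M)$.
\end{lemma}

\begin{proof}
Choose homogeneous classes $x_i\in\Omega^*(X)$ whose images in $\HH^*(M;\Z/2)$ form a basis of the image of $\gamma$. Complete it to a basis of $\HH^*(M;\Z/2)$ by homogeneous classes $\bar y_j$, and lift these to $y_j\in\MO^*(M)$. By Thom's theorem, the images of the $x_i$ and the $y_j$ form a basis of $\MO^*(M)$ over $\MO^*$. Let $x\in\Omega^q(X)$ lift $z$, and write its image in $\MO^q(M)$ as $\sum a_ix_i+\sum b_jy_j$.

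The map $\Laz\to\MO^*$ is surjective, since $\MO^*$ is generated by real projective spaces and Milnor hypersurfaces. Lift each $a_i$ to $\tilde a_i\in\Laz$ of the same degree, taking $\tilde a_i=0$ when $a_i=0$. As $\gamma(z)=0$, the $a_i$ of degree zero vanish. So $x'=x-\sum\tilde a_ix_i$ is again a lift of $z$, and its image is $\sum b_jy_j$. We show that all $b_j$ vanish.

For a monomial $\omega$ in the Stiefel--Whitney classes, consider the additive operation
$$S_\omega:\MO^*(M)\to\HH^*(M;\Z/2),\qquad[f]\mapsto f_*\omega(\nu_f),$$
where $\nu_f$ is the virtual normal bundle. It sends algebraic classes into the image of $\gamma$, because $\gamma$ commutes with pushforward and sends Chern classes to Stiefel--Whitney classes. Suppose that some $b_j$ is nonzero, and let $r$ be the least dimension of a nonzero $b_j$. For $\omega$ of degree $r$ we have
$$S_\omega\Bigl(\sum_jb_jy_j\Bigr)=\sum_{\dim b_j=r}\omega[b_j]\,\bar y_j,$$
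where $\omega[b_j]$ is the normal characteristic number. The left side lies in the image of $\gamma$, so all these numbers vanish. This is impossible, since characteristic numbers detect $\MO^*$.
\end{proof}

\begin{thm}\label{middle}
Let $q\geq1$. The kernel of $\gamma:\CH^q(X)\to\HH^q(M;\Z/2)$ is a subquotient of $[M_+,(E_q)_{hC_2}]$. If $d=2q$, then the following hold.
\begin{enumerate}
\item The kernel is a subquotient of $\HH^d(M;\Z)$ for even $q$, and of $\HH^d(M;\Z/2)$ for odd $q$. In particular, it is cyclic if $M$ is connected.
\item If $q$ is even and $M$ is orientable, then
$$(\gamma,\gamma_\CC):\CH^q(X)\to\HH^q(M;\Z/2)\oplus\HH^d(M;\Z)$$
is injective.
\end{enumerate}
\end{thm}

\begin{proof}
By Lemma \ref{lift}, the kernel of $\gamma$ is a quotient of the kernel of $\Omega^q(X)\to\MO^q(M)$. By Theorem \ref{main} and \eqref{isotropy}, the latter kernel embeds in the image of $[M_+,(E_q)_{hC_2}]\to\MR^q(M)$.

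The underlying spectrum of $E_q$ is $(2q-1)$-connected, and $C_2$ acts on its homotopy group $\pi_{2q}=\Z$ by $(-1)^q$. So $(E_q)_{hC_2}$ is $(2q-1)$-connected, and its group $\pi_{2q}$ is $\Z$ for even $q$ and $\Z/2$ for odd $q$. For $d=2q$ we get $[M_+,(E_q)_{hC_2}]=\HH^d(M;\pi_{2q}(E_q)_{hC_2})$. This proves (1).

For (2), suppose that $\gamma(z)=0$ and $\gamma_\CC(z)=0$, and let $x$ be a lift of $z$ as in Lemma \ref{lift}. Then $\cl(x)$ is the image of some $\alpha\in\HH^d(M;\Z)$. The composite $(E_q)_{hC_2}\to E_q^{C_2}\to\Sigma^{2q}\MU$ is the norm, which is multiplication by $2$ on $\pi_{2q}$. Hence $2\alpha=\gamma_\CC(z)=0$. Since $M$ is orientable, $\HH^d(M;\Z)$ is torsion-free, so $\alpha=0$. Theorem \ref{main} gives $x=0$, and therefore $z=0$.
\end{proof}

\begin{remark}
For $d<2q$ the group $[M_+,(E_q)_{hC_2}]$ is zero, and we recover Benoist's theorem \cite[Theorem 0.4]{Be}. The case $q=2$ of (2) is \cite[Proposition 4.2.4]{Wang}.
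\end{remark}

\end{document}
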